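# Splitting of the whiskers of resonant tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** *At a simple resonance, a perturbed system of $r+1$ rotators has a hyperbolic invariant torus with $r$ fast frequencies, whose whiskers agree to all orders in the perturbation parameter $\varepsilon$. We find the leading asymptotics of the logarithm of their distance, including the constant. The result holds for every $r\ge2$, every Diophantine rotation vector and almost every trigonometric potential of a given degree $N\ge r+1$, as $\varepsilon\to0$ in a set of density one. No second small parameter is introduced. For badly approximable rotation vectors the exponent is of order $\varepsilon^{-1/2r}|\log\varepsilon|^{1-1/r}$. In that case we also prove that the primary homoclinic orbits are transversal, count them, and find the exponents of all the splitting angles.*

## 1. Introduction

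Consider $d=r+1$ weakly coupled rotators,
$$\mathcal H=\tfrac12 I\cdot I+\varepsilon f(\varphi),\qquad \varphi=(\alpha,\beta)\in\mathbb T^r\times\mathbb T,\quad I\in\mathbb R^d,\quad \varepsilon>0 .\tag{1.1}$$
We work near the resonant torus $I=(\omega,0)$, where $\omega\in\mathbb R^r$ is Diophantine:
$$|\omega\cdot\nu|\ge C_0|\nu|^{-\tau}\quad\text{for }\nu\in\mathbb Z^r\setminus\{0\},\qquad |\nu|=\textstyle\sum_j|\nu_j| .\tag{1.2}$$
We call $\omega$ *badly approximable* if one can take $\tau=r-1$.

The perturbation breaks the resonant torus and leaves $r$-dimensional tori near the non-degenerate critical points of the $\alpha$-average $f_0(\beta)$ of $f$. Gentile and Gallavotti constructed these tori by resumming their Lindstedt series, in [GeG] for the elliptic case and in [GG] for the hyperbolic case; see also [T].

The torus at the maximum of $f_0$ has an unstable and a stable manifold, its *whiskers*. Their splitting is the source of chaotic motion near the resonance and the basis of Arnold's mechanism of instability [A]. It is invisible at every order in $\varepsilon$. For $r\ge2$, exponentially small upper bounds are known in general. Matching lower bounds have been obtained for special models, which have two or three special frequencies, infinitely many prescribed harmonics and an additional small parameter. The literature is discussed in Appendix A1.

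Here we treat (1.1) itself, with $f$ a trigonometric polynomial of degree at most $N$. Write $f=f_0(\beta)+g$, where $g$ belongs to the finite-dimensional space $\mathcal G$ of real functions
$$g=\sum_{\nu\ne0,\ |\nu|+|k|\le N}g_{\nu,k}\,e^{i(\nu\cdot\alpha+k\beta)} .$$
We suppose that $f_0$ attains its maximum at a single point, which is non-degenerate. We normalize so that this point is $\beta=0$, with $f_0(0)=0$ and $f_0''(0)=-\lambda_0^2$, $\lambda_0>0$. The *separatrix* $\beta^0(t)$ is the solution of
$$\dot\beta^0=\sqrt{-2f_0(\beta^0)},\qquad \beta^0(0)=\pi .\tag{1.3}$$
Let $a\in(0,\infty)$ be the half-width of the largest strip $|\operatorname{Im}t|<a$ in which $\beta^0$ is holomorphic. For the pendulum, $a=\pi/2$.

Follow the unstable whisker from $\beta=0$, and the stable whisker from $\beta=2\pi$, to the section $\beta=\pi$. There they are graphs $I=I^u(\alpha)$ and $I=I^s(\alpha)$. Their *distance* is
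$$\Delta=\max_\alpha|I^u(\alpha)-I^s(\alpha)| .$$
The orbits through the points where $I^u=I^s$ are the *primary homoclinic orbits*. At such a point both tangent spaces contain the direction of the flow. Their other $r$ principal angles $\vartheta_1\ge\dots\ge\vartheta_r$ are the *splitting angles*. The orbit is *transversal* if $\vartheta_r>0$.

The answer is expressed through the norm
$$\|\nu\|_\varepsilon=\frac{|\nu|}{N}\log\frac1\varepsilon+a\,\frac{|\omega\cdot\nu|}{\sqrt\varepsilon}.\tag{1.4}$$
Let $M_1\le\dots\le M_r$ be its successive minima on $\mathbb Z^r$. Thus $M_j=\|\nu^j\|_\varepsilon$, where $\nu^j$ is a shortest integer vector outside the linear span of $\nu^1,\dots,\nu^{j-1}$. We say that $\varepsilon$ is *$\kappa$-separated* if, for each $j$, all integer vectors outside that span other than $\pm\nu^j$ have norm at least $(1+\kappa)M_j$.

A set $\mathcal E\subset(0,1)$ has *density one* if its relative measure in $(0,\varepsilon)$ tends to $1$ as $\varepsilon\to0$. It has *logarithmic density one* if its relative measure in $(\varepsilon,1)$, with respect to $d\varepsilon/\varepsilon$, tends to $1$.

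**Theorem 1.** *Let $r\ge2$ and $N\ge r+1$, and let $\omega$ and $f_0$ be as above. For Lebesgue almost every $g\in\mathcal G$ there is a set $\mathcal E$ of density one such that the following holds as $\varepsilon\to0$ in $\mathcal E$.*

*(i) The distance between the whiskers is*
$$\Delta=\exp\big(-(1+o(1))M_1\big).\tag{1.5}$$

*(ii) Fix $\kappa>0$. If $\varepsilon$ is $\kappa$-separated and small enough, there are exactly $2^r|\det(\nu^1,\dots,\nu^r)|$ primary homoclinic orbits. All of them are transversal, and for each of them*
$$\vartheta_j=\exp\big(-(1+o(1))M_j\big),\qquad j=1,\dots,r .\tag{1.6}$$

*(iii) If $\omega$ is badly approximable, the conclusions of (ii) hold on a set of density one. For almost every $\omega$ they hold on a set of logarithmic density one.*

*Remarks.* (1) If $\omega$ is badly approximable, all the $M_j$ lie between two constant multiples of
$$\bar M=\varepsilon^{-1/2r}\big(\log(1/\varepsilon)\big)^{1-1/r}.\tag{1.7}$$
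For almost every $\omega$ one has $M_j=\varepsilon^{-1/2r+o(1)}$. In all cases
$$c\,\varepsilon^{-1/(2\tau+2)}\le M_1\le M_r=o(\varepsilon^{-1/2}).\tag{1.8}$$
These facts are checked in Appendix A2.

(2) Since $g$ has finitely many harmonics, the Poincaré–Mel'nikov integral of $g$ is $O(e^{-c/\sqrt\varepsilon})$. By (1.8) the true splitting is far larger.

(3) The theorem determines exponents, not prefactors, and it does not identify the exceptional potentials. See Section 7.

*The method is to regard each harmonic of the splitting as a holomorphic function of the coefficients of the potential. On bounded sets this function is essentially a polynomial, whose degree is small compared with the exponent to be computed. It is then enough to estimate it from below near one complex potential, and we choose an integrable one.*

Section 2 carries out an averaging on a strip of width of order $\log(1/\varepsilon)$. Section 3 constructs the splitting potential and proves the upper bounds. Section 4 studies the integrable test potentials, and Section 5 passes from them to almost every $g$. Theorem 1 is proved in Section 6. The appendices contain the review of the literature and three auxiliary arguments.

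## 2. Averaging on a wide strip

Fix $\delta\in(0,1/8)$ and set
$$\ell=\log\frac1\varepsilon,\qquad \Omega=\frac{\omega}{\sqrt\varepsilon},\qquad \sigma=(1-2\delta)\frac{\ell}{N},\qquad b=(1-2\delta)a .\tag{2.1}$$
Fix a Euclidean norm on $\mathcal G$, and let $\mathcal B$ be the ball $\|g\|<\varepsilon^{-\delta}$ in the complexification of $\mathcal G$.

Constants $C,c$ may depend on $\delta,\omega,N,f_0$. When $g$ is restricted to a bounded set they may also depend on that set. They never depend on $\varepsilon$ or $\nu$. All statements are for $\varepsilon$ small enough. We write $X\approx Y$ for $\varepsilon^CY\le X\le\varepsilon^{-C}Y$. By (1.8), such factors do not affect (1.5) or (1.6).

Put $I=(\omega+\sqrt\varepsilon A,\sqrt\varepsilon B)$ and multiply time by $\sqrt\varepsilon$. Up to a constant the Hamiltonian becomes $H_0+g$, where
$$H_0=\Omega\cdot A+\tfrac12A\cdot A+\tfrac12B^2+f_0(\beta).$$

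**Lemma 1.** *Given $K>0$, there is a canonical transformation, holomorphic in $g\in\mathcal B$ and real for real $g$, which turns $H_0+g$ into $H=H_0+P$, where*
$$|P|\le\sqrt\varepsilon\qquad\text{for }|\operatorname{Im}\alpha_j|<\sigma+K,\quad |\operatorname{Im}\beta|,|A|,|B|<K .\tag{2.2}$$
*For bounded $g$ and bounded $\operatorname{Im}\alpha$ it is $O(\sqrt\varepsilon)$-close to the identity. If $g=\sum_jV_j(\alpha_j)$, it acts separately on each pair $(\alpha_j,A_j)$ and leaves $(\beta,B)$ fixed.*

*Proof.* Use the original variables and fix an integer $n\ge2/\delta$. The usual Lie series recursion gives $\chi=\sum_{j=1}^n\varepsilon^j\chi_j$, with zero $\alpha$-average, whose time-one map $\phi_\chi$ satisfies
$$\mathcal H\circ\phi_\chi=\tfrac12I\cdot I+\varepsilon f_0+\sum_{j=2}^n\varepsilon^jZ_j(I,\beta)+O(\varepsilon^{n+1}).\tag{2.3}$$
The recursion involves only the divisors $I\cdot(\nu,k)$ with $\nu\ne0$ and $|\nu|+|k|\le nN$. These are bounded away from zero on a fixed complex neighbourhood of $(\omega,0)$. The functions $\chi_j$ and $Z_j$ are trigonometric polynomials of degree at most $jN$, and they are homogeneous of degree $j$ in the coefficients of $f$.

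We have $\varepsilon\cdot\varepsilon^{-\delta}e^{N\sigma}=\varepsilon^\delta$. Hence, for $g\in\mathcal B$, $|\operatorname{Im}\alpha_j|<\sigma+K+2$ and $|\operatorname{Im}\beta|<K+2$,
$$|\varepsilon f|\le C\varepsilon^\delta,\qquad|\varepsilon^j\chi_j|\le C\varepsilon^{j\delta}.$$
Keep the domain fixed and replace $\varepsilon$ by $s\varepsilon$ in $\mathcal H$ and $\chi$, with $s\in\mathbb C$ and $|s|\le c\varepsilon^{-\delta}$. On a domain smaller by a fixed amount, $\mathcal H\circ\phi_\chi$ is still defined and bounded. Cauchy's estimate in $s$ then bounds the remainder in (2.3) by $C\varepsilon^{(n+1)\delta}\le C\varepsilon^2$.

The $Z_j$ do not depend on $\alpha$, so they obey the better bound $|\varepsilon^jZ_j|\le C\varepsilon^{j(1-\delta)}$. The rescaling divides the Hamiltonian by $\varepsilon$, and we get $|P|\le C\varepsilon^{1-2\delta}\le\sqrt\varepsilon$.

For bounded $g$ and $\operatorname{Im}\alpha$ we have $\chi=O(\varepsilon)$, which gives the second assertion. If $g=\sum_jV_j(\alpha_j)$, the recursion splits into $r$ independent ones, which gives the third. ∎

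## 3. The splitting potential

Near $\beta=B=0$ there are real analytic canonical coordinates $(z,w)$ in which $\frac12B^2+f_0=G(zw)$, with $G'(0)=\lambda_0$ [Mo]. The following normal form is due to Eliasson [E]. We need it for complex $g$ and uniformly in $\sigma$, so a proof is given in Appendix A3.

**Lemma 2.** *There is $\rho>0$ with the following property. On $|\operatorname{Im}\alpha_j|<\sigma+3$, $|A_j|,|z|,|w|<\rho$, there is a canonical map $\Phi$ with $|\Phi-\mathrm{id}|\le C\sqrt\varepsilon$ and*
$$H\circ\Phi=e+\Omega\cdot A+\lambda zw+Q,\qquad|\lambda-\lambda_0|\le C\sqrt\varepsilon ,$$
*where $Q$ lies in the square of the ideal generated by $A_1,\dots,A_r$ and $zw$. All these objects are holomorphic in $g\in\mathcal B$ and real for real $g$.*

The torus is $A=z=w=0$. Its local whiskers are the Lagrangian manifolds $A=w=0$ and $A=z=0$.

*Remark.* For real $g$ the torus does not depend on $\delta$ or on any other choice. Indeed, in the original variables its local unstable whisker is the graph of a closed form $p(\varphi)$ over a neighbourhood of $\beta=0$, and $\mathcal H$ has a constant value $E$ on it. In that neighbourhood
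$$\tfrac12|\dot\varphi|^2-\varepsilon f-p\cdot\dot\varphi+E=\tfrac12|\dot\varphi-p|^2 .$$
The time average of $p\cdot\dot\varphi$ depends only on the rotation vector. So a second such torus with the same rotation vector has mean action at least that of the first, with equality only if it lies on the graph of $p$. By symmetry equality holds, and the tori coincide. The whiskers are the strong unstable and stable manifolds of the torus, so they coincide too.

The next construction follows Sauzin's method of the characteristic vector field [Sa], [LMS].

**Lemma 3.** *There is a function $L(\theta)=\sum_\nu L_\nu e^{i\nu\cdot\theta}$ on $\mathbb T^r$, holomorphic in $g\in\mathcal B$, such that*
$$|L_\nu|\le\exp\big(-(1-2\delta)\|\nu\|_\varepsilon\big).\tag{3.1}$$
*For real $g$ in a bounded set, $L$ is real and has the following properties.*

*(a) $\Delta\approx\max|\nabla L|$.*

*(b) The primary homoclinic orbits correspond bijectively to the critical points of $L$. At each of them, $\vartheta_j$ is $\approx$ the $j$-th largest singular value of the Hessian of $L$.*

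*Proof.* **Coordinates.** Let $\mathcal R$ be the rectangle $|\operatorname{Re}t|\le1$, $|\operatorname{Im}t|\le b$. Let $\mathcal R''\supset\mathcal R'\supset\mathcal R$ be slightly larger closed rectangles inside the strip $|\operatorname{Im}t|<a$.

For $\operatorname{Re}t\ll0$ the separatrix is given by $z=z_0e^{\lambda_0t}$, $w=0$, and a similar formula holds for $\operatorname{Re}t\gg0$. Hence $(\beta^0,\dot\beta^0)$ is bounded on every closed substrip. Choose $K\ge5$ in Lemma 1 larger than this bound for the substrip containing $\mathcal R''$.

Let $\Gamma(t,h)$ be the solution of the system $\frac12B^2+f_0$ with energy $h$ which starts at $\beta=\pi$ with $B>0$. For $t\in\mathcal R''$ and small complex $h$, the map $\Gamma$ is a canonical local biholomorphism. We use $q=(\alpha,t)$ as positions and $p=(A,h)$ as momenta.

**The whiskers as graphs.** Fix a large $T$. For $|\operatorname{Im}\psi_j|<\sigma+3$ and $t\in\mathcal R''$, take the image under $\Phi$ of the point
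$$\alpha=\psi-\Omega T,\qquad A=0,\qquad z=z_0e^{\lambda_0(t-T)},\qquad w=0,$$
and let it flow for the real time $T$. The only large term of the vector field is the real constant $\Omega$. By (2.2) and Gronwall's inequality, the end point is within $C\sqrt\varepsilon$ of $(\psi,0,\Gamma(t,0))$.

So this piece of the unstable whisker is the graph of a closed holomorphic form $p^u(q)=O(\sqrt\varepsilon)$ over $|\operatorname{Im}\alpha_j|<\sigma+2$, $t\in\mathcal R'$. In the same way the stable whisker at $\beta=2\pi$ gives a form $p^s$.

The periods of both forms along the $\alpha$-cycles equal those of the Liouville form on the torus. Therefore $p^u-p^s=dS$ with $S$ periodic in $\alpha$. We normalize $S(0,0)=0$. Then $|S|\le C\sqrt\varepsilon\,\ell\le1$.

Both whiskers have energy $e$, so $Y\cdot\nabla S=0$, where
$$Y=\int_0^1\partial_pH\big(q,p^s+s\nabla S\big)\,ds=(\Omega,1)+Y^1,\qquad|Y^1|\le C\sqrt\varepsilon .$$

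**Straightening $Y$.** Let $\mathcal D=\Omega\cdot\partial_\psi+\partial_t$. Consider the Banach algebra of functions $v=\sum_\nu v_\nu(t)e^{i\nu\cdot\psi}$, with $v_\nu$ continuous on $\mathcal R$ and holomorphic inside, and with norm $\sum_\nu e^{\sigma|\nu|}\sup|v_\nu|$. Define
$$(\mathcal Kv)_\nu(t)=\int_{t_\nu}^te^{i\Omega\cdot\nu(s-t)}v_\nu(s)\,ds,\qquad t_\nu=ib\operatorname{sign}(\Omega\cdot\nu),\quad t_0=0 .$$
On the segment of integration the exponential has modulus at most $1$. So $\mathcal K$ is a right inverse of $\mathcal D$, of norm at most $\operatorname{diam}\mathcal R$, and it preserves reality.

The field $Y^1$ is holomorphic on a domain larger by a fixed amount. By Cauchy's estimates, $v\mapsto Y^1\circ(\mathrm{id}+v)$ has size and Lipschitz constant $O(\sqrt\varepsilon)$ on a ball of fixed radius. Hence
$$v=\mathcal K\big[Y^1\circ(\mathrm{id}+v)\big]\tag{3.2}$$
has a unique small solution. It is $O(\sqrt\varepsilon)$ and holomorphic in $g$.

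The map $\mathrm{id}+v$ carries $\mathcal D$ to $Y$. So $F=S\circ(\mathrm{id}+v)$ satisfies $\mathcal DF=0$, that is,
$$F(\psi,t)=L(\psi-\Omega t),\qquad L=F(\cdot,0).$$
Since $|F|\le1$, we have $|L_\nu e^{-i\Omega\cdot\nu t}|\le e^{-\sigma|\nu|}$ for all $t\in\mathcal R$. Taking $t=t_\nu$ gives (3.1).

**Real $g$.** The changes of variables just used, and their inverses, have derivatives bounded by $\varepsilon^{-C}$ on the real region $|t|\le1/2$. Such maps change distances by at most a factor $\varepsilon^{-C}$. By the min-max formula, the same holds for the sines of principal angles.

The distance from a point of the graph of $p^u$ to the graph of $p^s$ is comparable to $|\nabla S|$, and $|\nabla S|\approx|\nabla L|$. Each real orbit segment of $Y$ meets the section $\beta=\pi$ exactly once, at $t=O(\sqrt\varepsilon)$, and these segments are labelled by $\theta\in\mathbb T^r$. This proves (a) and the correspondence in (b).

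At a zero of $\nabla S$ the principal angles between the graphs are comparable to the singular values of the Hessian of $S$. Up to the change of variables, this Hessian is the pull-back of that of $L$ by $(\psi,t)\mapsto\psi-\Omega t$. This proves the rest of (b). ∎

For fixed $\delta$ the construction depends continuously on $\varepsilon$, so the sets considered below are measurable.

## 4. Integrable test potentials

We now look for potentials at which (3.1) is almost attained. Uncoupled potentials $V_j(\alpha_j)$ do not split the separatrix. However, they make the fast rotations non-uniform, and so they spread a single harmonic in $\alpha$ over infinitely many harmonics in the uniformly rotating angles. A first order computation around such a system therefore sees harmonics of arbitrarily high order.

The computation involves the integral
$$J(x)=\int_{-\infty}^\infty\big(1-\cos\beta^0(t)\big)e^{ixt}\,dt,\qquad|J(-x)|=|J(x)| .$$
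Call $x>0$ *$\eta$-exceptional* if $|J(x)|<\eta\,e^{-ax}/(1+x)$. The following lemma is proved in Appendix A4.

**Lemma 4.** *The relative measure of the $\eta$-exceptional points in $[X,2X]$ tends to $0$ with $\eta$, uniformly in $X>0$.*

**Definition.** *An integer vector $\nu$ is* admissible *at $\varepsilon$ if $0<\|\nu\|_\varepsilon\le2M_r$ and $|\Omega\cdot\nu|$ is not $\varepsilon$-exceptional.*

**Lemma 5.** *There is a constant $R_0$ such that, for every admissible $\nu$,*
$$\sup\{|L_\nu(g)|:\ g\text{ complex},\ \|g\|\le R_0\}\ge\exp\big(-(1+2\delta)\|\nu\|_\varepsilon\big).\tag{4.1}$$

*Proof.* Consider the potentials
$$g=\sum_{j=1}^rV_j(\alpha_j)+\mu\,(1-\cos\beta)\,U(\alpha),\tag{4.2}$$
where $V_j$ and $U$ have zero average, bounded coefficients, and degrees at most $N$ and $N-1$ respectively. We compute $\partial_\mu L_\nu$ at $\mu=0$.

**The system at $\mu=0$.** The rotator $j$ has a motion $\alpha_j=\psi^*_j+a_j(\psi_j^*)$ of frequency $\omega_j$. Here $a_j=O(\varepsilon)$ is the unique small solution with zero average of
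$$\omega_j^2a_j''=-\varepsilon V_j'(\psi_j^*+a_j).\tag{4.3}$$
To obtain it, solve (4.3) by contraction up to an additive constant on the right. Multiplying by $1+a_j'$ and integrating shows that the constant vanishes. The solution is holomorphic in the coefficients of $V_j$.

Suppose first that $V_j$ and $U$ are real. By the Remark in Section 3, at $\mu=0$ both whiskers are the product of these motions with the separatrix. So $S=0$, and $Y$ is the Hamiltonian field on this manifold. By the last assertion of Lemma 1:

- $Y=(Y_1(\alpha_1),\dots,Y_r(\alpha_r),1)$ in the averaged variables;
- $\psi_j^*=\alpha_j+O(\sqrt\varepsilon)$ is a function of the averaged angle $\alpha_j$ alone, and its derivative along $Y$ is $\Omega_j$.

**First order in $\mu$.** Write the whiskers as graphs of closed forms in the rescaled variables before averaging. The two forms have equal periods. So their $\mu$-derivatives at $\mu=0$ are $c'\cdot d\psi^*+ds^{u}$ and $c'\cdot d\psi^*+ds^{s}$, with the same $c'$.

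Differentiating the Hamilton–Jacobi equation gives, along the unperturbed flow,
$$\dot s^{u,s}=-(1-\cos\beta)U+\mathrm{const}.$$
On the torus the first term vanishes. Hence the constant is zero, and $s^{u,s}$ are constant on the torus. Integrating from $\mp\infty$ gives Poincaré's formula for $s^u-s^s$.

The form $d(s^u-s^s)$ is the relative infinitesimal displacement of two coinciding Lagrangian manifolds, so it is the same in all canonical coordinates. Therefore, up to a constant,
$$\partial_\mu S\big|_{\mu=0}=-\sum_{\nu'}\gamma_{\nu'}\,J(\Omega\cdot\nu')\,e^{i\nu'\cdot(\psi^*-\Omega t)},\tag{4.4}$$
where $\gamma_{\nu'}$ are the Fourier coefficients of $U(\psi_1^*+a_1,\dots,\psi_r^*+a_r)$.

All these identities are holomorphic in the coefficients of $V_j$ and $U$. They therefore remain true for complex coefficients.

**Passing to the variable $\psi$.** At $\mu=0$, the product form of $Y$ shows that the solution of (3.2) has components $v_j(\psi_j,t)$, $j\le r$, and zero last component. Hence $\psi_j^*-\psi_j$ is a function of $(\psi_j,t)$ only. It is $O(\sqrt\varepsilon)$ for real $\psi_j$ and $t\in\mathcal R$, and $\mathcal D$ annihilates it. As in the proof of (3.1), its $n$-th harmonic at $t=0$ is at most $e^{-b|n\Omega_j|}$. So at $t=0$
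$$\psi^*=\psi+\bar\psi+O(e^{-c/\sqrt\varepsilon}),$$
with $\bar\psi=O(\sqrt\varepsilon)$ a complex constant. Since $S=0$ at $\mu=0$, the $\mu$-derivative of $v$ does not contribute to that of $L$. Thus (4.4) gives
$$\big|\partial_\mu L_\nu\big|_{\mu=0}\ge e^{-|\nu|}\,|\gamma_\nu|\,|J(\Omega\cdot\nu)|-Ce^{-c/\sqrt\varepsilon}.\tag{4.5}$$

**Choice of the potentials.** Let $s_j=\operatorname{sign}\nu_j$. Take
$$U=e^{i\sum_js_j\alpha_j},\qquad V_j=-\omega_j^2\sum_{l=1}^Ne^{ils_j\alpha_j}\ \text{ if }s_j\ne0,\qquad V_j=0\ \text{ if }s_j=0 .$$
The degree of $U$ is at most $r\le N-1$.

By symmetry it is enough to consider $s_j=1$. Put $u=e^{i\psi_j^*}$ and $ia_j=y=\sum_{n\ge1}y_nu^n$. Write $[\,\cdot\,]_n$ for the coefficient of $u^n$. Then (4.3) reads
$$n^2y_n=\varepsilon\Big[\sum_{l=1}^Nl\,u^le^{ly}\Big]_n .\tag{4.6}$$
This recursion has non-negative coefficients. So $y$ dominates, coefficient by coefficient, the solution obtained by keeping only $l=N$. That solution is
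$$y^*=-\frac2N\log\Big(1-\frac\varepsilon2u^N\Big).$$
Write $n=l+Nk$ with $1\le l\le N$. Keeping one term of (4.6), we get
$$y_n\ge\varepsilon\,l\,n^{-2}\,[e^{ly^*}]_{Nk}\ge n^{-3}(\varepsilon/2)^{k+1}\ge n^{-3}(\varepsilon/2)^{n/N+1}.$$
The coefficient $[ue^y]_n$ of $e^{i\alpha_j}$ equals $1$ for $n=1$ and is at least $y_{n-1}$ for $n>1$. Multiplying over $j$ gives
$$\gamma_\nu\ge|\nu|^{-3r}(\varepsilon/2)^{|\nu|/N+r}.$$

**Conclusion.** For admissible $\nu$, the first term in (4.5) is at least $\exp(-\|\nu\|_\varepsilon-C|\nu|-C\ell)$. Here $|\nu|\le N\|\nu\|_\varepsilon/\ell$. Moreover $\ell=o(\|\nu\|_\varepsilon)$ and $\|\nu\|_\varepsilon=o(\varepsilon^{-1/2})$ by (1.8). So the left side of (4.5) exceeds $e^{-(1+2\delta)\|\nu\|_\varepsilon}$. Cauchy's estimate on $|\mu|\le1$ gives (4.1). ∎

## 5. From one potential to almost all

We use two classical inequalities for a polynomial $p$ of degree $n$ and a ball $V\subset\mathbb R^k$.

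- Bernstein's inequality: the supremum of $|p|$ on the complex ball with the same centre and radius is at most $C_k^n\sup_V|p|$.
- The Remez inequality of Brudnyi and Ganzburg [BG]: for every measurable $E\subset V$,
$$\sup_V|p|\le\big(4k|V|/|E|\big)^n\sup_E|p| .\tag{5.1}$$

For complex $p$ one applies (5.1) to the real parts of $e^{i\phi}p$.

**Lemma 6.** *Let $R\ge R_0$ and let $\nu$ be admissible at $\varepsilon$. Then*
$$|L_\nu(g)|\ge\exp\big(-(1+3\delta)\|\nu\|_\varepsilon\big)\tag{5.2}$$
*for all real $g$ with $\|g\|\le R$, outside a set of measure at most $C\varepsilon^{\delta^2/9}$.*

*Proof.* Put $M=\|\nu\|_\varepsilon$ and $n=\lceil8M/\delta\ell\rceil$. By (1.8), $n\le9M/\delta\ell$. Let $p$ be the Taylor polynomial of degree $n$ of $g\mapsto L_\nu(g)$ at $0$. Since $|L_\nu|\le1$ on $\mathcal B$,
$$|L_\nu-p|\le2(R\varepsilon^\delta)^{n+1}\le\varepsilon^{\delta n/2}\le e^{-4M}\qquad\text{for complex }g,\ \|g\|\le R .$$
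By Lemma 5, the supremum of $|p|$ on this complex ball is at least $\frac12e^{-(1+2\delta)M}$. On the real set $E$ where (5.2) fails, $|p|\le2e^{-(1+3\delta)M}$. The two inequalities above give $(C/|E|)^n\ge\frac14e^{\delta M}$. Hence
$$|E|\le Ce^{-\delta M/n}\le C\varepsilon^{\delta^2/9}.\qquad∎$$

**Lemma 7.** *For almost every $g\in\mathcal G$ there is a set $\mathcal E_\delta$ of density one with the following property. For each $\varepsilon\in\mathcal E_\delta$ there are independent integer vectors $\tilde\nu^1,\dots,\tilde\nu^r$ which satisfy (5.2) and $\|\tilde\nu^j\|_\varepsilon\le(1+\delta)M_j$.*

*Proof.* Let $\varepsilon_k=(1+\delta)^{-k}$ and $\mathcal I_k=(\varepsilon_{k+1},\varepsilon_k]$. For all $\varepsilon\in\mathcal I_k$ take $\tilde\nu^j=\nu^j(\varepsilon_k)$. For large $k$,
$$\|\cdot\|_{\varepsilon_k}\le\|\cdot\|_\varepsilon\le(1+\delta)\|\cdot\|_{\varepsilon_k}\quad\text{on }\mathcal I_k,$$
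so the bound on the norms holds.

As $\varepsilon$ runs through $\mathcal I_k$, the number $|\Omega\cdot\tilde\nu^j|$ runs, with bounded distortion, through an interval from some $X$ to $\sqrt{1+\delta}\,X$. By Lemma 4, all the $\tilde\nu^j$ are admissible on a subset $\mathcal I_k'\subset\mathcal I_k$ whose relative measure tends to $1$.

Let $e_k(g)$ be the measure of the set of $\varepsilon\in\mathcal I'_k$ at which (5.2) fails for some $\tilde\nu^j$, divided by $|\mathcal I_k|$. Lemma 6 and Fubini's theorem give
$$\int_{\|g\|\le R}e_k(g)\,dg\le C\varepsilon_k^{\delta^2/9}.$$
The right side is summable in $k$, for each $R$. So $e_k(g)\to0$ for almost every $g$. ∎

## 6. Homoclinic orbits: proof of Theorem 1

Take $g$ for which Lemma 7 holds for all $\delta=1/n$, $n>8$. A diagonal argument gives a set $\mathcal E$ of density one whose small elements belong to any given $\mathcal E_{1/n}$. The whiskers do not depend on $\delta$. So it is enough to prove (1.5) and (1.6) on $\mathcal E_\delta$, with $O(\delta)$ in place of $o(1)$.

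For small $\varepsilon$ we have $\sum_{\nu\ne0}|\nu|^2e^{-\delta\|\nu\|_\varepsilon}\le1$. So (3.1) implies, for every $M>0$,
$$\sum_{\|\nu\|_\varepsilon\ge M}|\nu|^2|L_\nu|\le e^{-(1-3\delta)M}.\tag{6.1}$$

**(i)** By (6.1) and Lemma 7,
$$e^{-(1+3\delta)(1+\delta)M_1}\le|L_{\tilde\nu^1}|\le\max|\nabla L|\le e^{-(1-3\delta)M_1}.$$
Lemma 3(a) gives (1.5).

**(ii)** Take $\delta<\kappa$ so small that $(1-3\delta)(1+\kappa)>1+4\delta$. Let $\varepsilon$ be $\kappa$-separated. Then $\tilde\nu^j=\pm\nu^j$, by induction on $j$. Hence
$$e^{-(1+3\delta)M_j}\le|L_{\nu^j}|\le e^{-(1-2\delta)M_j}.\tag{6.2}$$

Use the local coordinates $x_j=\nu^j\cdot\theta+\arg L_{\nu^j}$. The matrix of this change of variables and its inverse are bounded by $\varepsilon^{-C}$. The derivative $\partial/\partial x_j$ annihilates every harmonic in the span of $\nu^1,\dots,\nu^{j-1}$. All the other harmonics, except $\pm\nu^j$, have norm at least $(1+\kappa)M_j$. By (6.1) and (6.2),
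$$\frac{\partial L}{\partial x_j}=-2|L_{\nu^j}|\,\big(\sin x_j+o(1)\big),\qquad j=1,\dots,r,\tag{6.3}$$
where the error is small in the $C^1$ norm with respect to $x$.

So $L$ has exactly one critical point near each solution of $\sin x_1=\dots=\sin x_r=0$, and no others. There are $2^r|\det(\nu^1,\dots,\nu^r)|$ such solutions on $\mathbb T^r$.

By (6.3), the Hessian in $x$ at each critical point has the form $\operatorname{diag}(\pm2|L_{\nu^j}|)\,(\mathbb 1+o(1))$. Its singular values are the numbers $2|L_{\nu^j}|$, arranged in decreasing order, up to factors $1+o(1)$. Now (6.2) and Lemma 3(b) give transversality and (1.6).

**(iii)** Appendix A2 shows that, for badly approximable $\omega$, the values of $\varepsilon$ which are not $\kappa$-separated have upper density $O(\kappa)$. It also shows that, for almost every $\omega$, their upper logarithmic density tends to $0$ with $\kappa$. It remains to apply (ii) with $\kappa$ tending to $0$ slowly enough as $\varepsilon\to0$. ∎

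## 7. Concluding remarks

For the pendulum $f_0=\cos\beta-1$ one has $a=\pi/2$ and $J(x)=2\pi x/\sinh(\pi x/2)$. There are then no $\varepsilon$-exceptional points, and $\nu^1$ is always admissible. Lemma 6 and the proof of (i) give a statement which excludes no value of $\varepsilon$.

**Theorem 2.** *Let $f_0=\cos\beta-1$, and let $r,N,\omega$ be as in Theorem 1. For all $\eta,R>0$ there is $c>0$ such that, for every small $\varepsilon$,*
$$e^{-(1+\eta)M_1}\le\Delta\le e^{-(1-\eta)M_1}$$
*for all $g\in\mathcal G$ with $\|g\|\le R$, outside a set of measure at most $\varepsilon^c$.*

The upper bound in (1.5) holds for every $g$ and every small $\varepsilon$. The lower bound cannot hold for every $g$, because the whiskers coincide when $g$ does not depend on $\beta$. The method does not decide whether a given potential is exceptional. Nor do we know whether values of $\varepsilon$ must really be excluded in part (i).

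The condition $N\ge r+1$ is used only to fit the potentials (4.2) into $\mathcal G$. The sharp constant depends on the shape of the spectrum: the extreme points of $\{|\nu|\le N\}$ lie on orthogonal axes, so the largest harmonics allowed by (3.1) are already generated by uncoupled rotators. Other spectra would require other test potentials.

Theorem 1 concerns one torus at a time and does not by itself give Arnold diffusion. For that one would have to control the splitting at all the tori along a path in action space, including the exceptional ones.

## Appendix A1. Earlier results

Hyperbolic tori at resonances were constructed by Treshchev [T] and Eliasson [E], and by resummation in [GG]. Elliptic ones are treated by resummation in [GeG]. The description of homoclinic orbits as critical points of a function on $\mathbb T^r$ is due to Eliasson [E]; see also [DG].

With one fast frequency the splitting has been analysed in depth, also when no extra small parameter is present; see [BFGS] and the references there. In that case the dominant harmonic does not depend on $\varepsilon$.

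With several fast frequencies, an exponent of order $\varepsilon^{-1/2r}$ was predicted by Chirikov [C]. Upper bounds were proved by Gallavotti [Ga], Simó [Si], Sauzin [Sa], and Lochak, Marco and Sauzin [LMS]. The proof of Lemma 3 is that of [Sa] and [LMS], carried out on the wide strip of Lemma 1.

The first matching lower bound with two fast frequencies is due to Delshams, Gelfreich, Jorba and Seara [DGJS], for the golden mean. Delshams, Gonchenko and Gutiérrez treated quadratic frequency ratios, with transversality [DGG1], and cubic frequency vectors [DGG2]. In these works the perturbation has infinitely many harmonics of prescribed size and carries an additional factor $\varepsilon^p$, so that the Poincaré–Mel'nikov integral dominates. Other examples of such dominance are in [GGM2]. Systems with one fast and one slow frequency are studied in [GGM1].

For finitely many harmonics, the dominance of high orders of perturbation theory was recognized on formal and numerical grounds by Simó [Si]; see also [SV]. We know of no earlier proof of a matching lower bound in this case for any $r\ge2$.

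Two ideas used here come from other problems. Pérez-Marco [P] combined polynomial dependence on parameters with a single example to prove generic divergence of perturbation series. Potentials with harmonics of one sign, which lead to positive recursions such as (4.6), go back to the semistandard map of Greene and Percival [GP].

## Appendix A2. Successive minima and separated values of $\varepsilon$

**Size of the minima.** By (1.2), $\|\nu\|_\varepsilon\ge c(\ell|\nu|+\varepsilon^{-1/2}|\nu|^{-\tau})$. Minimizing over $|\nu|$ gives the first inequality in (1.8), and $M_1\ge c\bar M$ if $\tau=r-1$.

For $\eta>0$, the integer vectors with $|\omega\cdot\nu|<\eta$ span $\mathbb R^r$. Indeed, as $r\ge2$ there is a non-zero one, and adding a multiple of it brings any integer vector into the set. So $M_r\le C_\eta\ell+a\eta\varepsilon^{-1/2}$, which gives the last relation in (1.8).

The unit ball of (1.4) has volume of order $\ell^{1-r}\sqrt\varepsilon=\bar M^{-r}$. By Minkowski's second theorem, $M_1\cdots M_r$ is of order $\bar M^r$. Together with the lower bound on $M_1$ this proves Remark (1), since almost every $\omega$ satisfies (1.2) for all $\tau>r-1$.

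**Badly approximable $\omega$.** Let $\varepsilon$ vary in $[\varepsilon_0/2,\varepsilon_0]$, and let $\kappa\le1$. All the minima are of order $\bar M$. So only a bounded number of vectors $\nu$ have norm at most $2M_r$ somewhere in this interval, and they satisfy $|\nu|\le C\bar M/\ell$. For two of them with $\nu\ne\pm\nu'$, (1.2) gives
$$\big||\omega\cdot\nu|-|\omega\cdot\nu'|\big|=\min_\pm|\omega\cdot(\nu\pm\nu')|\ge c(\bar M/\ell)^{1-r}=c\bar M\sqrt\varepsilon .$$
Hence the derivative of $\|\nu\|_\varepsilon-\|\nu'\|_\varepsilon$ with respect to $\ell$ has modulus at least $c\bar M-C\bar M/\ell\ge c'\bar M$. The two norms therefore differ by less than $\kappa M_r$ only on a set of relative measure $O(\kappa)$. Summing over the pairs bounds the proportion of values which are not $\kappa$-separated.

**Almost every $\omega$.** Let a prime denote the first $r-1$ components of a vector. Put $e^s=\bar M/\ell$ and consider the unimodular lattices
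$$\Lambda_s=\big\{x=(e^{-s}\nu',\ e^{(r-1)s}\omega\cdot\nu/\omega_r):\ \nu\in\mathbb Z^r\big\}.$$
Uniformly in $\nu$, we have $\|\nu\|_\varepsilon=(1+o(1))\,\bar M\,n(x)$, where
$$n(x)=N^{-1}\big(|x'|+|\omega'\cdot x'/\omega_r|\big)+a|\omega_rx_r|$$
is a fixed norm.

For almost every $\omega$, the curve $\Lambda_s$ is equidistributed in $SL_r(\mathbb R)/SL_r(\mathbb Z)$. This is a standard consequence of the ergodicity of the diagonal flow and Birkhoff's theorem, because $\omega'/\omega_r$ parametrizes the full unstable leaf.

Almost every lattice has no two vectors $x\ne\pm y$ with $n(x)=n(y)$. So the lattices which are strictly $2\kappa$-separated for $n$ form an open set, whose measure tends to $1$ as $\kappa\to0$. If $\Lambda_s$ is in this set and $s$ is large, then $\varepsilon$ is $\kappa$-separated. Since $ds/d\ell\to1/2r$, the claim on logarithmic density follows.

## Appendix A3. The normal form near the torus

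We prove Lemma 2 by Kolmogorov's iteration. For $1\le s\le2$ let $\mathcal U_s$ be the domain $|\operatorname{Im}\alpha_j|<\sigma+2+s$, $|A_j|,|z|,|w|<s\rho$, with $\rho$ small and fixed.

Give the monomial $e^{i\nu\cdot\alpha}A^lz^kw^{k'}$ the weight $|l|+\min(k,k')$. The functions of weight at least $1$ form the ideal $\mathcal J=(A,zw)$, and those of weight at least $2$ form $\mathcal J^2$. The generators of $\mathcal J$ Poisson commute. Hence $\{\mathcal J^2,\mathcal J\}\subset\mathcal J^2$, while $\{\mathcal J^2,F\}\subset\mathcal J$ for every $F$.

Suppose that on $\mathcal U_s$
$$H=e+H_{\rm lin}+Q+P_0+P_1,\qquad H_{\rm lin}=\Omega\cdot A+\lambda zw .$$
Here $P_j$ has weight $j$ and $|P_j|\le\eta$, the function $Q\in\mathcal J^2$ is bounded, and $|\lambda-\lambda_0|\le\lambda_0/2$. Suppose also that the average $T$ of $\partial_A^2Q$ on $A=z=w=0$ is within $1/2$ of the identity. Initially all this holds with $\eta=C\sqrt\varepsilon$.

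The operator $\mathcal L=\{\cdot,H_{\rm lin}\}$ multiplies the monomial above by $i\Omega\cdot\nu+(k-k')\lambda$. This number has modulus at least $\lambda_0/2$ if $k\ne k'$, and at least $C_0|\nu|^{-\tau}$ if $k=k'$ and $\nu\ne0$. In weights $0$ and $1$ the kernel is spanned by $1$, the $A_j$ and $zw$. Denote the projection on it by $[\,\cdot\,]$. On the complement, $\mathcal L^{-1}$ has norm at most $C\varsigma^{-C}$ from $\mathcal U_s$ to $\mathcal U_{s-\varsigma}$. This bound does not depend on $\sigma$ or $\varepsilon$.

Define $\chi=\xi\cdot\alpha+\chi_0+\chi_1$ in three steps.

1. Solve $\mathcal L\chi_0=P_0-[P_0]$.
2. Let $P_1'$ be the part of weight $1$ of $P_1+\{Q,\xi\cdot\alpha+\chi_0\}$. Choose $\xi$ so that $[P_1']$ is a multiple of $zw$. This is a linear system with matrix $-T$.
3. Solve $\mathcal L\chi_1=P_1'-[P_1']$.

Then $\{H,\chi\}$ equals the constant $-\Omega\cdot\xi$ plus $O(\varsigma^{-C}\eta)$. So the size of $\Omega$ does not enter the second order terms.

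After the time-one map of $\chi$, the Hamiltonian has the same form on $\mathcal U_{s-\varsigma}$. The new error is $\eta_+\le C\varsigma^{-C}\eta^2$, and $\lambda$ and $Q$ change by $O(\varsigma^{-C}\eta)$. With $\varsigma=2^{-n-1}$ at step $n\ge1$, the iteration converges on $\mathcal U_1$, and the total changes are $O(\sqrt\varepsilon)$. Each step is holomorphic in $g$ and preserves reality. ∎

## Appendix A4. The separatrix in complex time

Let $p\ge1$ be the degree of $f_0$. Where $\pm\operatorname{Im}\beta$ is large, put $\zeta=e^{\pm i\beta/2}$. The relation $\dot\beta^2=-2f_0$ gives $dt=c\,\zeta^{p-1}(1+O(\zeta))\,d\zeta$ with $c\ne0$. Hence, for some $t_*$,
$$t-t_*=c'\zeta^p(1+O(\zeta)),\qquad c'\ne0 .\tag{A4.1}$$

So a solution with $|\operatorname{Im}\beta|$ large at some time is singular at a nearby time. If $\beta^0$ were entire, its imaginary part would be bounded and it would be constant. Thus $a<\infty$. Also $a>0$, because $\beta^0$ is holomorphic near the real axis and in the half-planes $\operatorname{Re}t\ll0$ and $\operatorname{Re}t\gg0$.

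Let $\operatorname{Im}t_*=a$. Suppose $\operatorname{Im}\beta^0$ stays bounded along some sequence in the strip tending to $t_*$. Then so does $\dot\beta^0$, and the local existence theorem continues $\beta^0$ across $t_*$. Otherwise $|\operatorname{Im}\beta^0|\to\infty$ as $t\to t_*$, and (A4.1) holds. In that case $t_*$ is an isolated singularity, and $\cos\beta^0$ has a convergent Puiseux expansion whose leading term is a non-zero multiple of $(t-t_*)^{-2/p}$.

The line $\operatorname{Im}t=a$ therefore carries a finite, non-empty set of singularities $t_j+ia$. Move the contour of $J$ slightly above this line, leaving a loop around a vertical cut at each singularity. Watson's lemma gives, as $x\to+\infty$,
$$J(x)=e^{-ax}x^{2/p-1}\big(E(x)+o(1)\big),\qquad E(x)=\sum_jc_je^{ixt_j}.\tag{A4.2}$$
All the $c_j$ are non-zero, because $1/\Gamma(2/p)\ne0$.

*Proof of Lemma 4.* The translates of $E$ lie in a compact family of analytic functions, none of which vanishes identically. So, given $\kappa>0$, there is $\eta'>0$ such that $\{|E|<2\eta'\}$ has measure less than $\kappa$ in every unit interval.

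By (A4.2), there is then $X_0$ such that, for $X\ge X_0$ and $\eta\le\eta'$, the $\eta$-exceptional points have relative measure at most $2\kappa$ in $[X,2X]$.

On $[0,2X_0]$ the analytic function $J$ has finitely many zeros, and $J(0)>0$. So the same bound holds for all $X\le X_0$ once $\eta$ is small enough. ∎
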